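\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\Map}{\mathfrak{M}_\infty}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\dgr}{d_{\mathrm{gr}}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Con}{\mathcal{C}}
\newcommand{\Net}{\mathcal{N}}
\DeclareMathOperator{\osc}{osc}

\title{How fast random walks move on stable planar maps\\ and on their duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the simple random walks on an infinite Boltzmann planar map with large faces and on its dual, in both the dense and the dilute phase. We prove that the two walks have spectral dimensions $d_s$ and $d_s^\dagger$, and that
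\[\frac1{d_s}+\frac1{d_s^\dagger}=1.\]
Both are expressed through one resistance exponent, whose existence we establish. The main tool is a peeling process driven by excursions of the dual walk, along which effective conductances can only decrease slowly. The same exponent gives the sub-diffusivity exponent of the walk on the map and, as an application, the growth exponent of the number of pioneer edges of the dual walk.
\end{abstract}

\section{Introduction}

A \emph{peeling process} uncovers a random planar map one edge at a time, and the law of what remains hidden depends only on the length of its boundary. The next edge may be chosen by any rule which ignores the hidden part, so one can let a random walk choose it. Benjamini \& Curien~\cite{BC} proved in this way that the walk on the uniform infinite quadrangulation is sub-diffusive, and Curien \& Marzouk~\cite{CM1} improved the bound by counting the \emph{pioneer edges}, which are the steps of the walk that trigger a peeling step. For the uniform infinite triangulation, the spectral dimension $2$ and the displacement exponent $1/4$ were later obtained by Gwynne \& Miller~\cite{GM} and Gwynne \& Hutchcroft~\cite{GH} through a coupling with Liouville quantum gravity. This paper deals with the other universality classes of critical Boltzmann maps, those with large faces, to which the introduction of~\cite{CM1} points at its end.

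Give to a finite bipartite map the weight $\prod_f q_{\deg(f)/2}$, where $\q=(q_k)_{k\ge1}$ is admissible and critical. Let $W_\ell$ be the total weight of the maps with a boundary of length $2\ell$, and let $c_\q=\lim W_{\ell+1}/W_\ell$. We assume throughout that $\q$ has \emph{type} $a\in(3/2,5/2)$, meaning that $q_k\sim C c_\q^{-k}k^{-a}$ for some $C>0$, see~\cite{LGM,BuC,Cur}, and we put
\[\alpha=a-\tfrac12\in(1,2).\]
The case $a<2$ is called dense and the case $a>2$ dilute. Large Boltzmann maps converge locally to a one-ended map $\Map$~\cite{BS}. Its face-degrees have a heavy tail, so its dual $\Map^\dagger$ has vertices of high degree. Let $(X_n)_{n\ge0}$ be the simple random walk on $\Map$ started from the origin $o$, and let $(X^\dagger_n)_{n \ge 0}$ be the walk on $\Map^\dagger$ started from the root-face $o^\dagger$. We denote by $p_n$ and $p_n^\dagger$ their return probabilities at time $n$, given the map.

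\begin{thm}[One exponent governs both walks]\label{thm:main}
There is a constant $\zeta=\zeta(\q)$ with $\max(0,2-a)\le\zeta\le1/2$ such that
\[p_{2n}=n^{-\frac{\alpha}{\alpha+\zeta}+o(1)},\qquad p^\dagger_{2n}=n^{-\frac{\alpha}{\alpha-\zeta}+o(1)},\qquad \max_{k\le n}\dgr(o,X_k)=n^{\frac1{2(\alpha+\zeta)}+o(1)},\]
where each $o(1)$ tends to $0$ in probability. In particular the spectral dimensions $d_s=2\alpha/(\alpha+\zeta)$ of $\Map$ and $d_s^\dagger=2\alpha/(\alpha-\zeta)$ of $\Map^\dagger$ exist, and
\[\frac1{d_s}+\frac1{d_s^\dagger}=1.\]
Moreover, if $\q$ and $\q'$ have the same type and both $\zeta(\q)$ and $\zeta(\q')$ are positive, then $\zeta(\q)=\zeta(\q')$.
\end{thm}

The number $\zeta$ is a resistance exponent: two vertices which are $m$ edges apart along a very large face are at mean effective resistance $m^{\zeta+o(1)}$. We do not compute $\zeta$, and we do not prove that it is positive when $a\ge2$.

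\paragraph{Application.}
Peel $\Map$ along the dual walk as in~\cite{CM1}, filling in the finite holes, and let $\pi_n$ be the number of pioneer edges among the first $n$ steps of the walk.

\begin{prop}\label{prop:pioneer}
We have $\pi_n=n^{\frac{a-1}{\alpha-\zeta}+o(1)}$ in probability.
\end{prop}

Setting formally $a=5/2$ and $\zeta=0$ gives the exponents $1/4$ and $3/4$ predicted in~\cite{BC} for quadrangulations. For maps with large faces, it is known that $\Map$ is recurrent~\cite{BS}, that $\Map^\dagger$ is transient when $a<2$~\cite{BuC}, and that the walk on $\Map$ has displacement exponent at most $1/3$~\cite{CM2,CM3}. This last bound corresponds to $\zeta\ge\max(0,2-a)$. Lee~\cite{Lee} derived the Einstein relations on unimodular graphs from the existence and equality of two resistance exponents. Our Section~\ref{sec:walks} ends with arguments of this kind, and most of our work goes into the resistances themselves. Scaling limits of random walks have recently been obtained on tree-weighted maps~\cite{Hol,OAI} and on planar critical percolation clusters~\cite{DMMY}; the latter work also gives the existence of the exponents on the incipient infinite cluster, a Euclidean relative of the dense phase. We do not use these results.

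The proof rests on two ideas. First, a peeling process which follows excursions of the dual walk swallows a given boundary arc after a few attempts. Deleting the edges crossed by these excursions changes the square root of any conductance very little, so the conductance from the arc was small to begin with. This is the source of the duality relation. It was suggested by the way Lupu \& Werner~\cite{LW} follow the resistance along an exploration of the Gaussian free field. Second, we compare the Dirichlet energy on a large map with an energy which depends only on its metric, and we use the scaling limit of Curien, Miermont \& Riera~\cite{CMR} to carry test functions between maps of very different sizes. This replaces the sub-multiplicativity used by Barlow \& Bass~\cite{BB} on the Sierpi\'nski carpet.

\section{Peeling estimates}\label{sec:peeling}

We write $\Res$ and $\Con=1/\Res$ for effective resistances and conductances, with a dagger on the dual map. The \emph{energy} of a function $u$ is $\sum_e|\nabla u(e)|^2$, and $\osc(u;A)=\max_Au-\min_Au$. The notation $\lesssim$ hides constants, which may depend on $\q$ and on the exponents $\beta$ and $p$ below.

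\subsection{Peeling of a Boltzmann planar map}

We use the peeling of Budd~\cite{Budd}, and refer to~\cite{BuC,Cur} for the facts recalled here. The contour of the outer face of a map with half-perimeter $\ell$ consists of $2\ell$ \emph{sides} separated by corners. An \emph{arc} is an interval of this contour, which we also view as a set of vertices. Let $\P^{(\ell)}$ and $\P^{(\ell)}_\infty$ be the laws of the finite and of the infinite Boltzmann map with half-perimeter $\ell$. For $k\ge0$ put
\[w_k=W_kc_\q^{-k}\asymp(k+1)^{-a},\qquad \nu(k)=q_{k+1}c_\q^k,\qquad\nu(-k-1)=2w_k/c_\q.\]
Then $\nu$ is a probability on $\Z$, and the $\nu$-random walk converges without centring to an $(a-1)$-stable process. The function $h(\ell)=2\ell4^{-\ell}\binom{2\ell}{\ell}\asymp\sqrt\ell$ is harmonic for this walk killed on leaving the positive integers.

We describe a peeling step as the choice of a side of the outer face, followed by the \emph{deletion} of its edge. The faces which get merged with the outer face are \emph{discovered}. The connected components of what remains are called \emph{pieces}; they are the maps which fill in the holes in the usual description. In a finite piece with half-perimeter $\ell$, a step either discovers a face and leads to half-perimeter $\ell+k$, or deletes a bridge and leaves two pieces with half-perimeters $i$ on the left and $j=\ell-1-i$ on the right. The respective probabilities are
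\begin{equation}\label{eq:trans}
\nu(k)\,\frac{w_{\ell+k}}{w_\ell}\qquad\text{and}\qquad\frac{w_iw_j}{c_\q w_\ell}.
\end{equation}
Under $\P_\infty^{(\ell)}$ one replaces $w$ by $h$ for the infinite piece, before and after the step. At any stopping time, the pieces are independent Boltzmann maps given their perimeters and given which one is infinite.

\begin{lem}\label{lem:disk}
Under $\P^{(\ell)}$, the number of vertices divided by $\ell^\alpha$ converges in law to a positive variable and is bounded in $L^{3/2}$. The diameter divided by $\sqrt\ell$ is tight.
\end{lem}

\begin{proof}
The convergence is in~\cite{BuC,Cur}. Once biased by its number of vertices $V$, the map is coded by a bridge of length $\ell$ and by $\ell$ independent labelled mobiles~\cite{BDG}. By~\cite{LGM}, the sizes of the mobiles have tail exponent $1/\alpha>1/2$, and the labels, hence the diameter, are of order $\sqrt\ell$. So $(V/\ell^\alpha)^{1/2}$ has bounded mean under the biased law, which is the $L^{3/2}$ bound. Tightness passes to $\P^{(\ell)}$, whose density with respect to the biased law is bounded on $\{V\ge\varepsilon\ell^\alpha\}$.
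\end{proof}

All our explorations are made of the following local operations. Take an integer $m$, a piece with half-perimeter at least $4m$, and an arc $J$ of length at most $5m$. A \emph{move on $J$ at scale $m$} is a peeling which only selects sides of the \emph{current arc}, that is, the arc which replaces $J$ on the piece containing the rest of the contour. It may be stopped at any time. It must be stopped as soon as the deleted edge has its other side outside the current arc, or the current arc becomes longer than $C_0m$, where $C_0\ge 5$ is a constant. In a \emph{midpoint move}, $J$ has length $2m$, we always select a middle side of the current arc, and we also stop when its length leaves $[m,3m]$.

The pieces cut off by a bridge with both sides in the current arc are called \emph{interior}. The algorithm may look inside them, and it stops if one of them is infinite. The one or two other pieces left by the move are \emph{outgoing}. We call \emph{closed} the interior pieces and the outgoing pieces with half-perimeter less than $10m$, and we call the remaining ones \emph{open}. The \emph{frame} of the move consists of $J$, of the vertices of outgoing pieces which were on the current arc just before the last step, and of the contours of the closed outgoing pieces.

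The frame is a connected union of $O(1)$ arcs of length at most $m$, each lying on a piece present just before or just after the move. Let $U$ be the union of the frame and of the closed pieces. Every edge deleted by the move has both ends in $U$, and in the original map $U$ is attached to its complement only through the frame.

\begin{lem}\label{lem:move}
Let $m$ be large enough.
\begin{enumerate}[label=(\roman*)]
\item In a finite piece, the total number of vertices in the closed pieces of a move has $L^{3/2}$ norm $\lesssim m^\alpha$.
\item Consider a sequence of moves at scale $m$ whose number has mean at most $N$ under $\P^{(\ell)}$. Under $\P_\infty^{(\ell)}$, the probability that one of the closed pieces is infinite is $\lesssim N(m/\ell)^{\alpha+1}$.
\item For a midpoint move in a finite or infinite piece, each of the following events has probability at least $c>0$: the move cuts off an interior piece with half-perimeter in $[m/10,m/5]$; the last deleted edge has its other side among $m$ prescribed consecutive sides, lying outside $J$ and within $4m$ of it along the contour.
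\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{eq:trans}, at each step the other side of the deleted edge is one of the $m$ sides following the current arc with probability $\gtrsim m^{1-a}$. The number of steps is thus dominated by a geometric variable with mean $O(m^{a-1})$. In a finite piece, each step cuts off an interior piece with half-perimeter $k\le C_0m$ with probability $\lesssim(k+1)^{-a}$. Hence the half-perimeters $\ell_i$ of the closed pieces satisfy $\|\sum_i\ell_i^\alpha\|_2\lesssim m^\alpha$, and (i) follows from Lemma~\ref{lem:disk}.

Put $g(\ell)=h(\ell)/w_\ell\asymp\ell^{\alpha+1}$. Under $\P^{(\ell)}_\infty$, the probability of a given history in which the $i$-th piece is the infinite one is $g(\ell_i)/g(\ell)$ times the probability of this history under $\P^{(\ell)}$. Since $g(\ell_i)\lesssim m\ell_i^\alpha$ for closed pieces, (ii) follows.

For (iii), consider the histories in which the half-length of the current arc stays within $m/30$ of its initial value. On those, the law of the steps is comparable to that of the $\nu$-random walk, so this happens for $\lceil m^{a-1}\rceil$ steps with probability bounded below. After such a history neither event has occurred, and each occurs at the next step with probability $\gtrsim m^{1-a}$. It remains to sum over the steps.
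\end{proof}

Midpoint moves allow us to \emph{capture} an arc $I$ of length at most $m$, on a piece with half-perimeter at least $10m$. Perform a midpoint move just to the left of $I$. If it ends by deleting a side of $I$, then the part of $I$ to the left of that side lies in a closed piece. Otherwise $I$ is intact. Repeat with what remains of $I$ as long as it lies on an open piece. By (iii), applied to the $m$ sides following $I$, the number of moves has a geometric tail. In the end $I$ is cut into sub-arcs, which lie on closed pieces and are joined by single edges.

\subsection{Resistances along the boundary}

An \emph{excursion} from a side $e$ is a simple random walk on the dual map which starts in the outer face, crosses $e$, and is stopped when it returns to the outer face. Let $\mathsf H(e,f)$ be the probability, given the map, that it returns through the side $f$. If $x$ and $y$ are the ends of an arc $I$ in a finite map, then planar duality gives
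\begin{equation}\label{eq:duality}
\Res(x,y)=\sum_{e\in I,\,f\notin I}\mathsf H(e,f).
\end{equation}
Number the sides cyclically and put $H_\ell(k)=\E^{(\ell)}[\mathsf H(0,k)]=H_\ell(2\ell-k)$.

Deleting the edges crossed by an excursion is a peeling. If the excursion goes from side $0$ to side $k\ge1$, then the sides $k+1,\dots,2\ell-1$ end up on a single piece, with some half-perimeter $\ell+j$ where $j\ge-(k+1)/2$. The product of the probabilities~\eqref{eq:trans} telescopes, so $H_\ell(k)=\sum_j\kappa(k,j)w_{\ell+j}/w_\ell$ for coefficients $\kappa(k,j)\ge0$ which do not depend on $\ell$. Consequently $H_\ell(k)$ converges to $H(k)=\sum_j\kappa(k,j)$, and $H_\ell(k)\lesssim H(k)$ for $k\le\ell$. Define
\[R(m)=2\sum_{k\ge1}\min(k,m)H(k).\]
This function is increasing and concave. If $x$ and $y$ are $m\le\ell$ sides apart, then~\eqref{eq:duality} yields
\begin{equation}\label{eq:mean}
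\E^{(\ell)}[\Res(x,y)]\lesssim R(m)\qquad\text{and}\qquad\E^{(\ell)}[\Res(x,y)]\xrightarrow[\ell\to\infty]{}R(m).
\end{equation}

We now upgrade this first moment to all moments, and localise it. Fix $\beta\in(0,1]$ and $A>0$, and suppose that
\begin{equation}\label{eq:hyp}
R(s)\le As^\beta\qquad\text{for all }1\le s\le m.
\end{equation}
Let $Z_m(x,y)$ be the least $t$ such that the resistance between $x$ and $y$ inside the ball $B(x,t\sqrt m)$ is at most $tAm^\beta$. It satisfies the triangle inequality, it is $O(1)$ for neighbours, and it can only increase when computed in a piece rather than in the whole map.

\begin{lem}\label{lem:moments}
Assume~\eqref{eq:hyp} and let $p\ge1$. Under $\P^{(\ell)}$ and under $\P_\infty^{(\ell)}$, every arc $I$ of length at most $m$ satisfies $\E[\max_{x,y\in I}Z_m(x,y)^p]\lesssim1$, uniformly in $\ell$, $m$ and $A$.
\end{lem}

\begin{proof}
Consider two corners $x,y$ whose distance along the contour is $s\le\min(m,\ell)$. We first show that the variables $Z_s(x,y)$ form a tight family. For bounded $s$ this is trivial. For finite maps with $\ell<10s$ it follows from Lemma~\ref{lem:disk} and~\eqref{eq:mean}. For larger finite maps, capture the arc between $x$ and $y$ and apply the same bounds in the closed pieces. For an infinite map, cut the arc into about $1/\varepsilon$ arcs of length $\varepsilon s$ and capture each of them separately, at scale $\varepsilon s$. By Lemma~\ref{lem:move}(ii) all the closed pieces are finite except with probability $O(\varepsilon^\alpha)$, and we conclude as before.

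Next perform a midpoint move at scale $\lfloor s/4\rfloor$ next to the shorter arc between $x$ and $y$. Either this arc is left intact, or one of its sides is deleted and it is split into two arcs on \emph{different} pieces. With probability at least $c$ it is split in its middle third. Repeat this $k$ times for each pair of end corners obtained, always using the shorter arc between them, and leaving alone the pairs at distance less than a constant $s_0$. We get at most $2^k$ pairs $(x_j,y_j)$ in distinct pieces, at distances $s_j$ along the contours, such that
\[\E\Big[\sum_j(s_j/s)^2\mathbf 1_{\{s_j\ge s_0\}}\Big]\le(1-c/3)^k,\qquad Z_s(x,y)\le O(2^k)+\sum_j(s_j/s)^\gamma Z_{s_j}(x_j,y_j),\]
where $\gamma=\min(\beta,1/2)$. Given the exploration, the terms $\xi_j$ of the last sum are independent. The Hoffmann-J{\o}rgensen inequality~\cite[Proposition~6.8]{LT} states that $\E[(\sum\xi_j)^p]\le C_p(\E[\max\xi_j^p]+t^p)$ whenever $\P(\sum\xi_j>t)\le1/C_p$. By tightness, $t$ can be chosen depending only on $k$ and $p$.

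We may assume $\gamma p\ge2$. Let $Y$ be the supremum of $\E[Z_s(x,y)^p]$ over all the situations above, which is finite since $Z_s\lesssim m$. We have shown that $Y\le C'_p(1-c/3)^kY+C_{k,p}$, and taking $k$ large gives $Y\lesssim1$. Finally, dyadic chaining along $I$ bounds the $L^p$ norm of the maximum by a constant times $\sum_{j\ge0}2^{j/p-j\gamma}<\infty$.
\end{proof}

Since $R(s)\le s$, the lemma always applies with $\beta=A=1$. So the diameter of an arc of length $m$, divided by $\sqrt m$, has bounded moments of all orders, and $R(m)\lesssim\sqrt m$ because $\Res\le\dgr$. Excursions which cross a bridge give $H(k)\gtrsim k^{-a}$ for odd $k$. Altogether,
\begin{equation}\label{eq:bounds}
\max(1,m^{2-a})\lesssim R(m)\lesssim\sqrt m.
\end{equation}

\subsection{Swallowing an arc with dual excursions}

For $\beta\in(0,1/2]$, we say that a power of two $m$ is \emph{$\beta$-regular} if
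\[R(s)\le2R(m)(s/m)^\beta\quad\text{for all }s\le m,\qquad\text{and}\qquad R(2m)\le\tfrac32R(m).\]
Let $m$ be large and $\beta$-regular. We have $2\sum_{k\le2m}kH(k)\ge2R(m)-R(2m)\ge R(m)/2$. Choose a negative power of two $\delta$ with $\delta^\beta\le1/8$, so that $R(\delta m)\le R(m)/4$. Subtracting, we obtain
\begin{equation}\label{eq:macro}
\sum_{k\le2m}(k-\delta m)_+H(k)\ge R(m)/8.
\end{equation}

On a piece with half-perimeter at least $10m$, take three consecutive arcs $J$, $I$ and $J'$, of lengths $2m$, $\delta m$ and $2m$. A \emph{round} is the following move on $J\cup I\cup J'$. From each side of $J$ launch a Poisson number of independent excursions with mean
\[\lambda=\eta_0/R(m).\]
Follow them one after the other and delete the edges which they cross, until they are all finished or the move has to stop. (Deletions inside interior pieces play no role and are ignored.) The round \emph{succeeds} if one of its steps cuts off a finite interior piece containing all the sides of $I$.

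\begin{lem}\label{lem:success}
There are $\eta_0,C_0,c>0$, depending only on $\q$ and $\beta$, such that in any finite or infinite piece a round succeeds with probability at least $c$.
\end{lem}

\begin{proof}
We first work under $\P^{(\ell)}$ and let $\ell\to\infty$. Let $\Sigma_1$ be the sum of $\mathsf H(e,f)$ over $e\in J$ and $f\in J'$, and let $\Sigma_2\ge\Sigma_1$ be the sum over $e\in J$ and $f\notin J$. By~\eqref{eq:macro} we have $\E[\Sigma_1]\ge R(m)/9$, and by~\eqref{eq:duality} and Lemma~\ref{lem:moments} we have $\E[\Sigma_2^2]\lesssim R(m)^2$. The probability that exactly one excursion ends outside $J$, and that it ends in $J'$, is
\[\E[\lambda\Sigma_1\mathrm e^{-\lambda\Sigma_2}]\ge\eta_0/9-O(\eta_0^2)\ge\eta_0/10\]
for $\eta_0$ small. On this event the round succeeds, unless the current arc first becomes longer than $C_0m$. As $\ell\to\infty$, the half-length of the current arc evolves as a $\nu$-random walk, stopped at the latest when it would become negative. By harmonicity of $h$, this exception has probability $O(C_0^{-1/2})$, which is less than $\eta_0/20$ for $C_0$ large.

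Up to a success, the round does not touch the rest of the contour, and it changes the half-perimeter by some $j\in[-3m,C_0m]$. The probability of such a history depends on the piece only through the factor $w_{\ell+j}/w_\ell$, or $h(\ell+j)/h(\ell)$ in the infinite case. Both are bounded below when $\ell\ge10m$.
\end{proof}

To \emph{swallow} an arc $I_0$ of length at most $\delta m$, perform a round in which $I_0$ is an initial segment of $I$. An excursion which ends in $I$ or in $J'$ sends the corners between its two ends into interior pieces. So the corners of $I_0$ which are not in closed pieces after the round form a single arc $I_1$, lying on an open piece. Repeat with $I_1$, and so on until nothing is left. By Lemma~\ref{lem:success} the number $N$ of rounds has a geometric tail.

\begin{lem}[A quickly swallowed arc has small conductance]\label{lem:barrier}
Fix a map $G$, a piece $P$ of a peeling of $G$ with half-perimeter at least $10m$, an arc $I_0$ of $P$ of length at most $\delta m$, and a connected set $T$ of vertices of $G$ with finite complement. Suppose that with probability at least $1/2$ over the excursions, $I_0$ is swallowed in $N\le N_0$ rounds whose frames and closed pieces avoid $T$. Then the conductance inside $P$ between $I_0$ and $T$ is $\lesssim N_0^2/R(m)$.
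\end{lem}

\begin{proof}
Let $P_j$ be the piece which carries $I_j$, and let $\Con_j$ be the conductance between $I_j$ and $T$ inside $P_j$, so that $\Con_N=0$. Let $u$ be the corresponding equilibrium potential, with values $0$ on $I_j$ and $1$ on $T$. Its energy and its flux both equal $\Con_j$.

Along an excursion in $P_j$, add up the increments of $u$ along the crossed edges, oriented from left to right. The increments of $u$ around a face sum to zero, so after the first step this sum is a martingale. If one excursion is launched from every side of $P_j$, then each edge is crossed on average at most once in each direction. Let $\tau_j$ be the largest absolute value of these sums during the round. By Doob's inequality,
\begin{equation}\label{eq:doob}
\E[\tau_j^2\mid\text{previous rounds}]\lesssim\lambda\,\Con_j.
\end{equation}

We claim that $\Con_{j+1}\ge\Con_j-2\tau_j$ if the frame and the closed pieces of the round avoid $T$. We may assume $\Con_j>2\tau_j$. Add to $P_j$ a tree in $T$ connecting the vertices of $T\cap P_j$, and contract this tree as well as a spanning tree of $I_j$. In the resulting planar map, $\nabla u$ is a flow of strength $\Con_j$ between two vertices. It is therefore the dual gradient of a function $v$ on the faces, which is multi-valued with period $\Con_j$. Since $J$ avoids $T$, all the excursions start in the same face, on which we choose the value $0$. The sums above are then the values of $v$ along the excursions.

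Let $\psi$ be a continuous function which has slope $0$ on $[-\tau_j,\tau_j]+\Con_j\Z$ and slope $1$ elsewhere. The dual gradient $\vartheta$ of $\psi\circ v$ is a flow from $I_j$ to $T$ of strength $\Con_j-2\tau_j$, and it vanishes on the deleted edges. Moreover $\sum\vartheta^2\le\sum\vartheta\,\nabla u=\Con_j-2\tau_j$. By Thomson's principle the conductance after the round is at least $\Con_j-2\tau_j$. Closed pieces avoid $T$ and contribute nothing to it, so the claim follows.

On the event of the statement we thus have $\sqrt{\Con_0}\le\sum_{j<N_0}2\tau_j/\sqrt{\Con_j}$, where terms with $\Con_j=0$ are omitted. By~\eqref{eq:doob} this sum has mean $\lesssim N_0\sqrt\lambda$. The event has probability at least $1/2$ and $\Con_0$ does not depend on the excursions, whence $\Con_0\lesssim N_0^2\lambda$.
\end{proof}

\section{Existence of \texorpdfstring{$\zeta$}{zeta} via the scaling limit}\label{sec:existence}

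The goal of this section is the following result.

\begin{prop}\label{prop:zeta}
The limit $\zeta(\q)=\lim_{m\to\infty}\log R(m)/\log m$ exists. It takes at most one positive value among the sequences $\q$ of a given type.
\end{prop}

By the main theorem of~\cite{CMR}, there is a constant $s_\q>0$ such that a Boltzmann map with $n$ vertices, with distances divided by $(s_\q n)^{1/(2\alpha)}$, converges in law for the Gromov--Hausdorff topology to a non-trivial compact space whose law depends only on $a$. Let $\M_\ell$ be a Boltzmann map conditioned to have between $n$ and $2n$ vertices, where $n=\lceil\ell^\alpha/s_\q\rceil$. Then $\ell^{-1/2}\M_\ell$ also converges to a limit which depends only on $a$.

We take $\ell=Km$, where $K$ and $m$ are powers of two, and we put $r=\lceil\sqrt m\rceil$. In this section, \emph{with high probability} refers to the limit $m\to\infty$ followed by $K\to\infty$. We write $X\preceq Y$ if for every $\varepsilon>0$ we have $X\le K^\varepsilon Y$ with high probability. When $X$ and $Y$ depend on a vertex, a radius or a function, the inequality is required for all choices simultaneously.

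\subsection{Cutting the map into cells}

\begin{lem}\label{lem:volume}
In $\M_\ell$ we have $s^{2\alpha}\preceq|B(x,s)|\preceq s^{2\alpha}$ for all vertices $x$ and all $s\in[r/10,\sqrt\ell]$.
\end{lem}

\begin{proof}
Distinguish a vertex $v_*$, which changes the law by a factor at most $2$, and code the map by a labelled mobile. Distances to $v_*$ are the labels up to a shift, and the distance between two vertices is at most $2$ plus twice the oscillation of the labels between them in contour order. The rescaled label process converges to a process which is H\"older continuous of every order less than $1/(2\alpha)$~\cite{LGM}. This gives the lower bound.

For the upper bound, explore an infinite sequence of independent unconditioned mobiles, one labelled vertex at a time. Independently of the past, each vertex has probability $\gtrsim s^{-2\alpha}$ of having a child whose label is lower by at least $3s$, since a face of degree of order $s^2$ suffices for this. If $|B(v_*,s)|>ts^{2\alpha}$ in one of the mobiles, then for some $z\in s\Z$ this mobile has at least $ts^{2\alpha}-1$ vertices with label at most $z$, none of which has such a child. For a given $z$, such a run of failures occurs among the first $3n$ vertices with probability $\lesssim K^\alpha\mathrm e^{-ct}$. The first mobile of size at least $n-1$ is independent of its starting time, and it starts before time $n$ with probability bounded below. When the diameter is at most $K\sqrt\ell$, only $O(K^{3/2})$ values of $z$ matter. So in $\M_\ell$,
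\[\P\big(|B(v_*,s)|>ts^{2\alpha},\ \mathrm{diam}\le K\sqrt\ell\big)\lesssim K^{4}\mathrm e^{-ct}.\]
Finally, if some ball of radius $s/2$ has more than $ts^{2\alpha}$ vertices, then it contains $v_*$ with conditional probability $\gtrsim K^{-\alpha}$. Take $t=K^\varepsilon$ and sum over dyadic $s$.
\end{proof}

Given a map with a boundary, perform a midpoint move at scale $m$. Continue with a midpoint move in each open piece, on an arc which meets the frame of the move that created it, and so on in depth-first order until all the pieces are closed. We call these moves \emph{cells}. For a cell $c$, let $F_c$ be its frame, let $z_c$ be a vertex of $F_c$, and let $V_c$ be the set of vertices in its closed pieces. The sets $V_c$ partition the vertices.

We shall estimate the cells under $\P^{(k)}$, with $k\in[\ell/L,L\ell]$ and $L$ fixed. Let us explain why this gives the same estimates in $\M_\ell$, for a suitable choice of the outer face. By~\cite{LGM}, except with a probability which is small when $L$ is large, $\M_\ell$ has $O(n)$ edges and has a face with half-degree in this range. Re-rooting at that face, the total weight of those maps on which the estimates fail is
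\[\lesssim\sum_{k=\ell/L}^{L\ell}\frac nk\,q_kW_k\,\P^{(k)}(\text{failure})\le C_L\,\ell^{-\alpha-1}\max_k\P^{(k)}(\text{failure}).\]
The total weight of the maps with between $n$ and $2n$ vertices is of order $n^{-1-1/\alpha}\asymp\ell^{-\alpha-1}$, so the transfer is valid.

\begin{lem}\label{lem:cells}
Under $\P^{(k)}$ the mean number of cells is $O(K^\alpha)$. In $\M_\ell$ the cells satisfy the following.
\begin{enumerate}[label=(\roman*)]
\item Every frame has diameter $\preceq r$. Under~\eqref{eq:hyp}, we have $Z_m(x,y)\preceq1$ whenever $x$ and $y$ lie in the same frame.
\item With high probability $|V_c|<K^{-1/4}n$ for every cell $c$.
\item Every ball of radius $r$ meets $\preceq1$ frames.
\end{enumerate}
\end{lem}

\begin{proof}
Call a cell \emph{heavy} if $|V_c|\ge c_1m^\alpha$. For $c_1$ small, Lemmas~\ref{lem:disk} and~\ref{lem:move}(iii) show that each cell is heavy with probability bounded below, given the previous ones. The mean number of vertices is $O(\ell^\alpha)$, so the mean number of cells is $O(K^\alpha)$. Now (i) follows from Lemma~\ref{lem:moments} with $p$ large. By Lemma~\ref{lem:move}(i), the mean number of cells which violate (ii) is $O(K^{\alpha-3(\alpha-1/4)/2})$, which tends to $0$.

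For (iii), put $t=\lceil\log^2K\rceil$. With high probability any $t$ consecutive cells include a heavy one, and we may assume that there are at least $t$ cells. The cells form a tree in which each has at most two children. Given a cell, go to its nearest ancestor (possibly itself) whose subtree has at least $t$ cells, and then to the first heavy cell of this subtree. This mapping is $O(t^2)$-to-one and travels at most $2t$ generations, hence a distance $\preceq r$ in the map. So it suffices to count heavy cells. A heavy cell has $\succeq m^\alpha$ vertices of $V_c$ within distance $3r$ of its frame: either all of $V_c$ is that close, or this part of $V_c$ contains a ball of radius $r$. These sets are disjoint, and Lemma~\ref{lem:volume} concludes.
\end{proof}

\subsection{Comparison with a metric energy}

For a function $f$ on the vertices of $\M_\ell$, put
\[\Net(f)=\max_X\sum_{x\in X}\osc(f;B(x,r))^2,\]
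where $X$ ranges over the sets of vertices at mutual distance at least $r$. By Lemma~\ref{lem:volume}, such a set has $\preceq K^\alpha$ points, and $\preceq t^4$ of them lie in any ball of radius $tr$, for $t\ge1$. When $X$ is maximal, every edge lies in one of the balls $B(x,r)$. Hence, if a family $Y$ of vertices has $\preceq1$ members in each ball of radius $r$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:chain}
\sum_{y\in Y}\osc(f;B(y,tr))^2\preceq t^8\Net(f).
\end{equation}

\begin{prop}\label{prop:compare}
Fix $\beta\in(0,1/2]$ and $\eta>0$, and write $B_x=B(x,\eta\sqrt\ell)$ and $2B_x=B(x,2\eta\sqrt\ell)$. The following holds for all vertices $x,y$ of $\M_\ell$ such that $2B_x$ and $2B_y$ are disjoint.
\begin{enumerate}[label=(\roman*)]
\item Under~\eqref{eq:hyp}, there is a function $f$, equal to $0$ on $B_x$ and to $1$ on $B_y$, such that $\Net(f)\preceq Am^\beta\,\Con(2B_x,2B_y)$.
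\item If $m$ is $\beta$-regular, then every function $f$ equal to $0$ on $2B_x$ and to $1$ on $2B_y$ satisfies $\Con(B_x,B_y)\preceq\Net(f)/R(m)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of (i)]
Let $u$ be the equilibrium potential between $2B_x$ and $2B_y$, and set $f=u(z_c)$ on $V_c$. By Lemmas~\ref{lem:volume} and~\ref{lem:cells}, the set $V_c$ lies within distance $o(\sqrt\ell)$ of $z_c$, so $f$ has the required values on $B_x$ and $B_y$.

If a vertex of $V_c$ is an end of an edge deleted by another cell $c'$, then it belongs to $F_c\cap F_{c'}$. Consequently the oscillation of $f$ on a ball is at most the sum of $\osc(u;F_c)$ over the frames which meet this ball. By Lemma~\ref{lem:cells}, we get $\Net(f)\preceq\sum_c\osc(u;F_c)^2$. For every $\varepsilon>0$, the bound on $Z_m$ shows that with high probability each term is at most $K^\varepsilon Am^\beta$ times the energy of $u$ in $B(z_c,K^\varepsilon r)$. Every edge lies in $\preceq K^{4\varepsilon}$ of these balls, and (i) follows.
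\end{proof}

\begin{proof}[Proof of (ii)]
Fix a small $\theta>0$, and put $b=\lceil K^\theta r\rceil$ and $\Lambda=\lceil K^\theta\rceil$. A \emph{pocket} of a ball is a connected component of its complement with fewer than $K^{-\theta}n$ vertices. There are at most $2K^\theta$ other components. The \emph{filled ball} $B^\bullet(z,s)$ is the union of $B(z,s)$ and of its pockets. If a ball is contained in a filled ball, then so are its pockets. By Lemma~\ref{lem:volume}, filled balls of radius $3b$ have diameter $o(\sqrt\ell)$.

\emph{Step 1: cut-off functions.} For each cell $c$, cover the part of $F_c$ which lies on its open pieces by $O(1)$ arcs of length at most $\delta m$, and swallow each of these arcs separately. By Lemmas~\ref{lem:move}(i), \ref{lem:moments} and~\ref{lem:success}, except with probability $O(K^{-3(\alpha-\theta)/2})$, this takes at most $K^\theta$ rounds, the frames of the rounds lie in $B(z_c,b)$, and their closed pieces have fewer than $K^{-\theta}n$ vertices in total. In that case the frames and the closed pieces lie in $B^\bullet(z_c,b)$.

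The mean number of arcs is $O(K^\alpha)$. So with high probability the map is such that, for every arc, the event above has conditional probability at least $1/2$. Apply Lemma~\ref{lem:barrier} to each arc and to each component $T$ of the complement of $B^\bullet(z_c,b)$. Conductance is sub-additive in both arguments. We thus obtain a function $\varphi_c$ on the open pieces of $c$, equal to $1$ on $F_c$ and to $0$ outside $B^\bullet(z_c,b)$, with energy $\lesssim K^{3\theta}/R(m)$. We set $|\nabla\varphi_c|=0$ on all other edges. These functions have the following property.
\begin{itemize}
\item[$(*)$] If a path $\gamma$ is not contained in any filled ball of radius $b$, then it meets a frame $F_c$ such that $\sum_{e\in\gamma}|\nabla\varphi_c(e)|\ge1$.
\end{itemize}
Indeed, let $c$ be the first cell which deletes an edge of $\gamma$ or for which $V_c$ meets $\gamma$. Just before this move, $\gamma$ lies in the piece on which it is performed. The path has a vertex outside $B^\bullet(z_c,b)$, a set which contains $V_c\cup F_c$. From this vertex until it first meets $F_c$, the path stays in an open piece of $c$, which proves $(*)$.

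\emph{Step 2: deep pockets.} A path inside a filled ball of radius $b$ may still have a large diameter, so we isolate the places where this can happen. Call a pocket of $B(z,b)$ \emph{deep} if it reaches distance $\Lambda b$ from $z$. Choose vertices $z_1,z_2,\dots$ greedily, and put $Q_j=B^\bullet(z_j,3b)$: among the balls of radius $b$ contained in none of $Q_1,\dots,Q_{j-1}$, the ball $B(z_j,b)$ is one which has a deep pocket $D_j$ with as many vertices as possible. When this stops, every filled ball of radius $b$ with a deep pocket lies in some $Q_j$.

The connected sets $D_j\cup B(z_j,b)$ are disjoint. To see this, let $i<j$. The ball $B(z_j,b)$ avoids $B^\bullet(z_i,b)$, since otherwise it would lie in $Q_i$. So $D_i\cup B(z_i,b)$ is either disjoint from $D_j$ or contained in it, and the latter would contradict the choice of $z_i$. Pick in each $D_j$ a vertex at distance $\Lambda b$ from $z_j$. These vertices are at mutual distance at least $\Lambda b$, so by Lemma~\ref{lem:volume} every ball of radius $\Lambda b$ contains $\preceq1$ of the $z_j$. With high probability it contains fewer than $\Lambda/10$ of them. From now on we keep only the $Q_j$ which are maximal for inclusion.

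\emph{Step 3: an admissible metric.} Let $\gamma$ be a simple path from $B_x$ to $B_y$. We cut it into consecutive portions. If the current vertex lies in some $Q_j$, we \emph{jump} to the vertex which follows the last visit of $\gamma$ to $Q_j$; it is at distance $3b+1$ from $z_j$. Otherwise we follow $\gamma$ until the portion traversed is no longer contained in any filled ball of radius $b$ (a \emph{full} portion) or, failing that, until it enters some $Q_j$ (a \emph{short} portion). Apart from its last vertex, a full or short portion lies in a filled ball $B^\bullet(z,b)$ with no deep pocket, so it has diameter $O(\Lambda b)$.

Consider two successive jumps, through $Q_i$ and $Q_j$, with no full portion between them. We claim that $\dgr(z_i,z_j)\le10b$. If the jumps are adjacent, then $B(z_i,3b+1)$ meets $Q_j$. It is not inside a pocket of $B(z_j,3b)$, by maximality of $Q_i$, so it meets $B(z_j,3b)$. If they are separated by a short portion in $B^\bullet(z,b)$, then $B(z_i,3b+1)$ and $B(z_j,3b+1)$ both meet $B^\bullet(z,b)$. Neither is inside a pocket of $B(z,b)$, since this pocket would contain $D_i$ or $D_j$ and be deep. So both meet $B(z,b)$, and the claim holds.

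Each $Q_j$ is used at most once, so by Step~2 fewer than $\Lambda/10$ jumps can occur in a row without a full portion. Hence successive full portions start at distance $O(\Lambda b)$ from each other. Likewise the first one starts in $2B_x$ and the last one in $2B_y$, because filled balls have diameter $o(\sqrt\ell)$. Define
\[\sigma(e)=\max_c\ \osc\big(f;B(z_c,K^{3\theta}r)\big)\,|\nabla\varphi_c(e)|.\]
By $(*)$, the $\sigma$-length of a full portion is at least the change of $f$ between its start and the start of the next full portion. Thus $\gamma$ has $\sigma$-length at least $1$. By the extremal length principle, Lemma~\ref{lem:cells}(iii) and~\eqref{eq:chain},
\[\Con(B_x,B_y)\le\sum_e\sigma(e)^2\lesssim\frac{K^{3\theta}}{R(m)}\sum_c\osc\big(f;B(z_c,K^{3\theta}r)\big)^2\preceq K^{27\theta}\,\frac{\Net(f)}{R(m)}.\]
Since $\theta$ is arbitrarily small, this proves (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:zeta}}

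Let $\zeta^+$ and $\zeta^-$ be the upper and lower limits of $\log R(m)/\log m$, which lie in $[0,1/2]$ by~\eqref{eq:bounds}. We show that if $\q$ and $\q'$ have the same type and $\zeta^+(\q')>0$, then $\zeta^+(\q)\le\zeta^-(\q')$. Both assertions follow from this, the first one by taking $\q'=\q$. Primes refer to $\q'$. Suppose on the contrary that we can choose
\[\zeta^-(\q')<\beta'<\beta<\zeta^+(\q),\qquad\beta'\ne\zeta^+(\q'),\qquad0<\beta''<\min(\beta',\zeta^+(\q')).\]

We first select the scales. The sequence $R(2^j)2^{-\beta j}$ has infinitely many records. Start from one and increase $j$ as long as $R(2^{j+1})>\frac32R(2^j)$. This keeps producing records, and it stops by~\eqref{eq:bounds}. So $\q$ has arbitrarily large $\beta$-regular scales $m_1$. Next, for every $K$, the sequence $\q'$ has arbitrarily large $\beta''$-regular scales $m'$ such that
\begin{equation}\label{eq:slow}
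R'(s)\le2R'(m')(s/m')^{\beta'}\qquad\text{for }m'\le s\le Km'.
\end{equation}
Indeed, consider $\phi(j)=\log_2R'(2^j)-\beta'j$, which has bounded increments. If $\beta'<\zeta^+(\q')$, then $\phi$ is unbounded above and below, so it has late records followed by arbitrarily long stretches without a record. Otherwise $\phi$ tends to $-\infty$. We then take a late record $j_0$ of $R'(2^j)2^{-\beta''j}$, and we let $\log_2m'$ maximise $\phi$ on $[j_0,\infty)$.

Fix a small $\varepsilon>0$, and fix $\eta>0$ such that the limit of $\ell^{-1/2}\M_\ell$ has diameter larger than $100\eta$ with probability at least $0.99$. Choose $K_0$ large, then $K$ much larger, and then $m_1$ and $m'$ very large. Put $\ell=K_0m_1$ and $\ell'=Km'$. We can couple $\M=\M_\ell$ and $\M'=\M'_{\ell'}$ so that, after rescaling, they are in a correspondence of distortion at most $K^{-1}$ with probability at least $0.99$. We shall apply Proposition~\ref{prop:compare} twice in each map, once with the ratio $K_0$ and once with the ratio $K$. With positive probability all the events involved occur. Take $x,y$ in $\M$ at distance at least $100\eta\sqrt\ell$, and corresponding vertices $x',y'$ in $\M'$. Below, balls are centred at these vertices, their radii are given after rescaling, and $C$ denotes constants which may depend on $K_0$ but not on $K$.
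\begin{enumerate}
\item In $\M$, apply (ii) at scale $m_1$ to any function with values in $[0,1]$ which separates the balls of radius $32\eta$. The conductance between the balls of radius $16\eta$ is at most $C/R(m_1)$.
\item In $\M$, apply (i) at scale $\ell/K$, with $A=2R(m_1)m_1^{-\beta}$. We get a function $f$, equal to $0$ and $1$ on the balls of radius $8\eta$, with $\Net(f)\le CK^{-\beta+\varepsilon}$.
\item Carry $f$ to $\M'$ through the correspondence. The new function $f'$ equals $0$ and $1$ on the balls of radius $4\eta$. By~\eqref{eq:chain} in $\M$, it satisfies $\Net(f')\le CK^{-\beta+2\varepsilon}$.
\item In $\M'$, apply (ii) at scale $m'$. The conductance between the balls of radius $2\eta$ is at most $CK^{-\beta+3\varepsilon}/R'(m')$.
\item In $\M'$, apply (i) at scale $\ell'/K_0$. By~\eqref{eq:slow} we may use the exponent $\beta''$ and $A=2R'(m')K^{\beta'}(\ell')^{-\beta''}$. We get a function which takes the values $0$ and $1$ and whose metric energy at this scale is at most $CK^{\beta'-\beta+3\varepsilon}$.
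\end{enumerate}
At the last scale a separated set has at most $K_0^3$ points, so by the Cauchy--Schwarz inequality this metric energy is at least $K_0^{-3}$. This is a contradiction when $3\varepsilon<\beta-\beta'$ and $K$ is large.\qed

\section{Random walks and pioneer edges}\label{sec:walks}

We return to $\Map$. Doubling its root-edge turns it into a map with law $\P^{(1)}_\infty$, and changes resistances by bounded factors. A peeling is \emph{filled-in} if we only perform, and count, steps in the infinite piece; we let $P_n$ be the half-perimeter of this piece after $n$ steps. Write $B_r=B(o,r)$, and let $F_r$ be the set of faces whose vertices all lie in $B_r$. In this section \emph{with high probability} means with probability tending to $1$ as $n$ or $r$ tends to infinity.

We need three known facts. For every filled-in peeling and every $\varepsilon>0$, with $\ell=n^{1/(a-1)}$, the following holds with high probability.
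\begin{enumerate}[label=(G\arabic*)]
\item We have $P_k\le\ell^{1+\varepsilon}$ for all $k\le n$, and $P_k\ge\ell^{1-\varepsilon}$ for all $k\ge n$.
\item At time $n$ the infinite piece avoids $B_{\ell^{1/2-\varepsilon}}$, while the discovered faces and the finite pieces lie in $B_{\ell^{1/2+\varepsilon}}$.
\item The ball $B_r$ has between $r^{2\alpha-\varepsilon}$ and $r^{2\alpha+\varepsilon}$ vertices, all of degree at most $r^\varepsilon$.
\end{enumerate}
Fact (G1) follows from the scaling limit of the perimeter~\cite{BuC,Cur} and from the supermartingale $1/h(P_k)$. Fact (G2) and the volume in (G3) are proved in~\cite{CM2}. The bound on the degrees follows by mass transport from the exponential tail of the root-degree~\cite{BS}. By (G2), with high probability the faces incident to $B_r$ and the finite components of its complement lie in $B_{r^{1+\varepsilon}}$. We use this without further mention.

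\begin{prop}\label{prop:four}
For all $\varepsilon>0$ and $L>1$, with high probability,
\begin{align*}
&\text{(a)}\quad\Con(B_r,B_{r^{1+\varepsilon}}^c)\le r^{-2\zeta+\varepsilon},&&\text{(b)}\quad\Con^\dagger(F_r,F_{r^{1+\varepsilon}}^c)\le r^{2\zeta+\varepsilon},\\
&\text{(c)}\quad\Res(o,B_r^c)\le r^{2\zeta+\varepsilon},&&\text{(d)}\quad\Res^\dagger(F_r,F_{r^L}^c)\le r^{-2\zeta+\varepsilon}.
\end{align*}
\end{prop}

\begin{proof}
It suffices to prove each bound with $C\varepsilon$ in place of $\varepsilon$.

(b) Put $\ell=r^{2+\varepsilon}$ and $m=\lceil\ell^{1-\varepsilon}\rceil$. Peel for $\lceil\ell^{a-1}\rceil$ steps and cut the contour of the infinite piece into $\ell^{\varepsilon+o(1)}$ arcs of length at most $m$. Capture each arc separately. By Lemma~\ref{lem:move}(ii), with high probability all the closed pieces are finite. By Lemma~\ref{lem:moments} their contours lie in $B_{r^{1+C\varepsilon}}$, hence so do the pieces themselves, for a larger $C$.

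For each arc, concatenate the unit current flows inside the closed pieces with the deleted sides of the arc. This gives a unit flow between the ends of the arc, whose mean energy is $\lesssim R(m)$ by~\eqref{eq:mean}. The sum of these flows is a finitely supported circulation, with energy at most $r^{2\zeta+C\varepsilon}$ with high probability. It is the dual gradient of a finitely supported function on the faces. For the unit circulation along the contour itself, this function is the indicator of the faces outside the infinite piece, and our flows only modify it inside the closed pieces. It therefore equals $1$ on $F_r$ and $0$ outside $F_{r^{1+C\varepsilon}}$.

(c) We use the slowest algorithm of~\cite{CM1}. Mark a corner at $o$ and always peel the side opposite to the mark. When the mark is cut off in a finite piece, move it to the end of the deleted bridge which lies on the infinite piece. By (G2), after $r^{2(a-1)+\varepsilon}$ steps the mark is outside $B_r$, and by (G1) the half-perimeter has stayed below $r^{2+C\varepsilon}$.

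The mark moves at step $k$ with probability $\lesssim P_k^{1-a}$. From any value in $[s,2s]$, the half-perimeter jumps above $16s$ with probability $\gtrsim s^{1-a}$, and it then returns below $2s$ with probability at most $h(2s)/h(16s)\le1/2$. So the mean time spent in $[s,2s]$ is $\lesssim s^{a-1}$, and the mean number of moves of the mark is $O(\log r)$. By~\eqref{eq:mean} in the finite pieces, the resistance between successive marks has mean $\lesssim R(r^{2+C\varepsilon})$. This proves (c).

Suppose now that $\zeta=0$. To a function on the faces, associate the function on the vertices given by its maximum over the incident faces. By (G3) this multiplies energies by at most $r^{C\varepsilon}$. Hence (b) implies (a), and (c) implies (d).

We may thus assume $\zeta>0$, and we take $\beta=\zeta/2$. For every large $x$ there is a $\beta$-regular scale of size $x^{1+o(1)}$. To find it, start from the last record of $R(2^j)2^{-\beta j}$ with $2^j\le x$, and increase $j$ as long as $R(2^{j+1})>\frac32R(2^j)$. Since $R(2^j)=2^{\zeta j+o(j)}$ and $2^\beta<2^\zeta<3/2$, the index obtained is $(1+o(1))\log_2x$.

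(a) Proceed as in (b), with a regular scale $m=\ell^{1-\varepsilon+o(1)}$ and arcs of length at most $\delta m$, and swallow the arcs instead of capturing them. Let $T$ be the infinite component of the complement of $B_{r^{1+C\varepsilon}}$. For each arc, except with probability $\ell^{-\varepsilon(\alpha+1)+o(1)}$, there are at most $r^\varepsilon$ rounds, their frames lie in this ball, and their closed pieces are finite, so that they avoid $T$. With high probability Lemma~\ref{lem:barrier} therefore applies to all the arcs. Every path from $B_r$ to $T$ enters the infinite piece through its contour, so summing over the arcs gives (a).

(d) Put $\ell_j=r^{2+(j-1)\varepsilon}$ for $j\ge0$, and choose regular scales $m_j=\ell_jr^{-\varepsilon+o(1)}$. Peel for $\ell_0^{a-1}$ steps, so that the faces outside the infinite piece belong to $F_r$. Then perform successive rounds on the infinite piece, at scale $m_j$ if the number of steps so far is between $\ell_j^{a-1}$ and $\ell_{j+1}^{a-1}$. By (G1) the perimeter is always large enough for this. Stop when $j$ exceeds $3L/\varepsilon$. By (G2), a face outside $F_{r^L}$ has then been discovered.

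A successful round at scale $m_j$ makes the half-perimeter drop by at least $\delta m_j/2$ in one step, and each step does so with probability $\lesssim m_j^{1-a}$. By Lemma~\ref{lem:success}, the total number of rounds is thus at most $r^{C\varepsilon}$ with high probability.

Let $U$ consist of the faces initially outside the infinite piece and of those discovered since, and let $\rho=\Res^\dagger(U,F_{r^L}^c)$. Before a round, let $v$ be the dual potential with unit flux, equal to $0$ on $U$ and to $\rho$ outside $F_{r^L}$. Let $\tau$ be the largest value of $v$ seen by the excursions of the round. Optional stopping gives $\P(\tau>t)\le\lambda/t$, where $\lambda\le r^{-2\zeta+C\varepsilon}$. The function $(v-\tau)_+$ vanishes on the new set $U$ and has energy at most $\rho-\tau$, so the round decreases $\rho$ by at most $\tau$. At the end $\rho=0$. Its initial value is therefore at most $r^{-2\zeta+C\varepsilon}$ with high probability, and this value is at least $\Res^\dagger(F_r,F_{r^L}^c)$.
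\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The exponent $\zeta$ is that of Proposition~\ref{prop:zeta}, which also gives the last assertion, and its bounds come from~\eqref{eq:bounds}. Put $d=2\alpha+2\zeta$ and $d^\dagger=2\alpha-2\zeta>1$. Let $\sigma_r$ be the exit time of $X$ from $B_r$, and let $\sigma_r^\dagger$ be that of $X^\dagger$ from $F_r$. We write $\mathrm P$ and $\mathrm E$ for the law of the walks given the map. For each $\varepsilon>0$, the inequalities below hold with high probability.

\emph{Lower bounds on the exit times.} Fix a time $t$. For an oriented edge $e$, let $\varpi(e)$ be the probability that the walk started from $e$ reaches distance $3r^{1+2\varepsilon}$ from $e$ by time $t$. Decompose according to the last visit to $B_r$. By (a), the sum of $\varpi$ over the edges of $B_r$ is at most $tr^{-2\zeta+C\varepsilon}$. Call an edge \emph{good} if this bound holds around it, and if the balls of radii $r/4$ and $r$ around it have $r^{2\alpha\pm2\varepsilon}$ edges. The root-edge is good with high probability.

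Let each good edge with $\varpi(e)>tr^{-d+C'\varepsilon}$ spread a unit mass uniformly over the edges within distance $r/4$. The senders to a given edge all lie within distance $r$ of any one of them, so for $C'$ large no edge receives more than $r^{-\varepsilon}$. By the mass transport principle, the root-edge is a sender with probability at most $r^{-\varepsilon}$. The same argument applies to the dual walk, using (b). Hence
\begin{equation}\label{eq:exit}
\mathrm P(\sigma_r\le t)\le t\,r^{-d+C\varepsilon}\qquad\text{and}\qquad\mathrm P(\sigma^\dagger_r\le t)\le t\,r^{-d^\dagger+C\varepsilon}.
\end{equation}

\emph{The walk on $\Map$.} The mean exit time from $B_r$ is at most $\Res(o,B_r^c)$ times the sum of the degrees in $B_r$. So (c) gives $\mathrm E[\sigma_r]\le r^{d+C\varepsilon}$. With~\eqref{eq:exit} we get $\sigma_r=r^{d+o(1)}$, which is the statement on the displacement.

Now take $r=n^{1/d+\varepsilon}$, so that $\mathrm P(\sigma_r\le2n)\le1/2$. The Cauchy--Schwarz inequality gives $p_{2n}\ge r^{-2\alpha-\varepsilon}$. Conversely, restarting the walk at its first return to $o$ after time $\sigma_r$ shows that $\sum_{k\le2n}p_k\le2\deg(o)\Res(o,B_r^c)$. Since $p_{2k}$ is non-increasing, $p_{2n}\le r^{2\zeta+\varepsilon}/n$. The two bounds give $p_{2n}=n^{-2\alpha/d+o(1)}$.

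\emph{The Green function on $\Map^\dagger$.} Let $g$ be the dual potential with unit flux from $o^\dagger$ to the complement of $D=F_{r^{20}}$, on which it vanishes. For every $t>0$, the function $\min(g,t)$ has energy at most $t$. We claim that
\begin{equation}\label{eq:green}
g\le r^{C\varepsilon}\ \text{ everywhere},\qquad\text{and}\qquad g\le r^{C\varepsilon}s^{-2\zeta}\ \text{ outside }F_s\text{ for all }1\le s\le r.
\end{equation}
Let $s=r^{j\varepsilon}$ with $1\le j\le1/\varepsilon$, and let $t$ be the maximum of $g$ outside $F_{s^{1+2\varepsilon}}$. Let $\varphi$ be the equilibrium potential of (a) at radius $s$, and let $\Con\le s^{-2\zeta+\varepsilon}$ be its energy. The edges on which $\varphi$ crosses a uniformly chosen level contain a dual cycle which surrounds $F_s$ and lies in $F_{s^{1+2\varepsilon}}$. This cycle uses an edge $e$ with probability at most $|\nabla\varphi(e)|$. By the Cauchy--Schwarz inequality, $\min(g,t)$ oscillates by at most $\sqrt{\Con t}$ on one of these cycles.

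The set $\{g\ge t\}$ is connected and contains $o^\dagger$, so it meets this cycle. By the minimum principle, $g\ge t-\sqrt{\Con t}$ on $F_s$. On the other hand, truncating $g$ at its minimum over $F_s$ shows that this minimum is at most $\Res^\dagger(F_s,D^c)$. Using (d), we conclude that $t\lesssim s^{-2\zeta+\varepsilon}$. Finally $g$ varies by at most $1$ across an edge, and $F_{r^{2\varepsilon}}$ has at most $r^{C\varepsilon}$ faces. This proves~\eqref{eq:green}.

\emph{The walk on $\Map^\dagger$.} The degrees of the faces of $F_s$ sum to at most $r^{C\varepsilon}s^{2\alpha}$. Summing~\eqref{eq:green} over dyadic shells gives
\[\mathrm E[\sigma_r^\dagger]\le\sum_{f\in F_r}\deg(f)g(f)\le r^{d^\dagger+C\varepsilon}.\]
With~\eqref{eq:exit} we get $\sigma_r^\dagger=r^{d^\dagger+o(1)}$, and as before $p^\dagger_{2n}\ge n^{-2\alpha/d^\dagger+o(1)}$.

For the upper bound, put $n=\lfloor r^{d^\dagger}\rfloor$ and $y=p^\dagger_{4n}/\deg(o^\dagger)$. By the Cauchy--Schwarz inequality, $\mathrm P(X^\dagger_{2n}\in F_s)\le r^{C\varepsilon}s^\alpha\sqrt y$. We count the returns to $o^\dagger$ between times $2n$ and $4n$, and we use~\eqref{eq:green}, \eqref{eq:exit} and $\alpha>2\zeta$:
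\[ny\le\mathrm E[g(X^\dagger_{2n})]+4n\,\mathrm P(\sigma^\dagger_{r^{20}}\le4n)\le r^{C\varepsilon}\big(r^{\alpha-2\zeta}\sqrt y+r^{-2\zeta}\big).\]
In other words $r^{2\alpha}y\le r^{C\varepsilon}(\sqrt{r^{2\alpha}y}+1)$, whence $y\le r^{-2\alpha+C\varepsilon}$. This gives $p^\dagger_{2n}=n^{-2\alpha/d^\dagger+o(1)}$ and completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pioneer}]
Apply (G2) to the peeling along the dual walk. With high probability, the walk is still in $F_r$ when it has crossed $r^{2(a-1)-\varepsilon}$ pioneer edges, and it has left $F_r$ by the time it has crossed $r^{2(a-1)+\varepsilon}$ of them. Since $\sigma_r^\dagger=r^{2(\alpha-\zeta)+o(1)}$, we obtain $\pi_n=n^{(a-1)/(\alpha-\zeta)+o(1)}$.
\end{proof}

\end{document}
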